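\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm, amssymb, amsmath}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Optimal error term in the lower bound on $|A+\lambda A|$ for algebraic $\lambda$}
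\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $|A+\lambda A|\geq H(\lambda)|A|-O(|A|^{1-1/d})$ for every finite $A\subset\C$ and every algebraic $\lambda$ of degree $d$, where $H(\lambda)$ is the sharp constant of Krachun and Petrov. The exponent is best possible for each $d$, and the result extends to sums of several dilates and to all real linear operators. For totally positive algebraic integers we show that the true error term is $\log^{d-1}|A|$. The main proof combines an adelic Brunn--Minkowski inequality with a variational argument, which shows that extremal sets have as small a boundary as convex bodies.
\end{abstract}

\section{Introduction}

For a finite set $A\subset\C$ and a number $\lambda$, write $\lambda A:=\{\lambda a: a\in A\}$. We ask how small the sumset $A+\lambda A$, or more generally $A+\lambda_1A+\dots+\lambda_kA$, can be when $|A|$ is given.

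For rational coefficients Bukh \cite{Bukh} found the minimum up to an error $o(|A|)$. Balog and Shakan \cite{BS} for $k=1$, and Shakan \cite{Sh} for all $k$, reduced this error to $O(1)$. For transcendental $\lambda$ the ratio $|A+\lambda A|/|A|$ tends to infinity, as Konyagin and \L aba \cite{KL} showed; the rate was found by Conlon and Lim \cite{CLtr}. For algebraic coefficients the answer involves the following quantity.

\begin{definition}
Let $k\geq1$ and let $\lambda_0,\dots,\lambda_k$ be non-zero elements of a number field $K$ which is generated by the ratios $\lambda_i/\lambda_0$. Let $\cO$ be its ring of integers, $d:=[K:\Q]$ and $\mathfrak a:=\lambda_0\cO+\dots+\lambda_k\cO$. Put
\[
H=H(\lambda_0,\dots,\lambda_k):=\frac1{\Nm(\mathfrak a)}\prod_{\sigma:K\to\C}\bigl(|\sigma\lambda_0|+\dots+|\sigma\lambda_k|\bigr).
\]
We abbreviate $H(1,\lambda)$ to $H(\lambda)$ and set $H(0):=1$.
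\end{definition}

By Gauss's lemma, $H(\lambda)$ is $\prod_\sigma(1+|\sigma\lambda|)$ times the leading coefficient of the minimal polynomial of $\lambda$ over $\Z$. Krachun and Petrov \cite{KP1} conjectured that $|A+\lambda A|\geq H(\lambda)|A|-o(|A|)$, and in \cite{KP2} they proved this for algebraic integers. Conlon and Lim \cite{CLalg} then proved $|\sum\lambda_iA|\geq H|A|-o(|A|)$ for all algebraic coefficients.

Much better error terms are known for a smaller main term. For irreducible coprime families of integer $d\times d$ matrices, Yan \cite{Y1,Y2} recently proved that
\[
\Bigl|\sum\mathcal L_iA\Bigr|\geq\Bigl(\sum|\det\mathcal L_i|^{1/d}\Bigr)^d|A|-O(|A|^{1-1/d}).
\]
This was conjectured in \cite{CLlin}, where a power saving was obtained for two matrices. For dilates, the constant in this bound equals $H$ only when each $|\sigma(\lambda_i/\lambda_0)|$ is independent of $\sigma$. For the golden ratio, for instance, it is $4$, while $H=2+\sqrt5$. Outside this special case, as far as we know, not even a power saving was available with the constant $H$. Our main result gives the sharp constant and the optimal exponent together.

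\begin{theorem}\label{thm:number}
Let $\lambda_0,\dots,\lambda_k$, $K$ and $d$ be as above, and let $V$ be a non-zero $K$-vector space, for example $\C$. Then
\[
\min_{A\subset V,\ |A|=n}|\lambda_0A+\dots+\lambda_kA|=Hn+O(n^{1-1/d}),
\]
where the implied constant depends only on the $\lambda_i$. For $\lambda=2^{1/d}$ there are $c>0$ and arbitrarily large $A$ with $|A+\lambda A|\leq H(\lambda)|A|-c|A|^{1-1/d}$.
\end{theorem}

The case $d=1$ is the theorem of Shakan. The next result settles the operator form of the problem, \cite[Conjecture 1]{KP2}, with an error term. For $\cT\in\End(\R^m)$ let $H^*(\cT)$ be the minimum of $H(\lambda)$ over the algebraic eigenvalues $\lambda$ of $\cT$.

\begin{theorem}\label{thm:operator}
Let $\cT\in\End(\R^m)$ have an algebraic eigenvalue, and let $d$ be the largest degree of an eigenvalue $\lambda$ with $H(\lambda)=H^*(\cT)$. Then
\[
\min_{A\subset\R^m,\ |A|=n}|A+\cT A|=H^*(\cT)\,n+O_{\cT}(n^{1-1/d}).
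\]
If $\cT$ has no algebraic eigenvalue, this minimum divided by $n$ tends to infinity.
\end{theorem}

\begin{rem}
For rational matrices $H^*(\cT)$ is the constant $H^\circ(\cT)$ of \cite{KP2}. For real matrices the definition of $H^\circ$ has to be amended as above: multiplication by $\sqrt2$ on $\R$ has $H^\circ=\infty$, while the correct constant is $(1+\sqrt2)^2$.
\end{rem}

The exponent $1-1/d$ is optimal as a function of the degree, but for a particular $\lambda$ the truth can be very different.

\begin{theorem}\label{thm:positive}
Let $\lambda$ be an algebraic integer of degree $d\geq2$ all of whose conjugates are positive reals. There are $C,c>0$ such that every finite $A\subset\C$ with $|A|\geq2$ satisfies
\[
|A+\lambda A|\geq H(\lambda)|A|-C\log^{d-1}|A|,
\]
while $|A+\lambda A|\leq H(\lambda)|A|-c\log^{d-1}|A|$ for some arbitrarily large $A$.
\end{theorem}

For example, $|A+\frac{3+\sqrt5}2A|\geq5|A|-O(\log|A|)$, and the logarithm is necessary. We do not determine the exact order of the error for every individual $\lambda$. In particular, we do not know whether it is logarithmic for the golden ratio.

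Section \ref{sec:prelim} contains the constructions for Theorem \ref{thm:number} and the deduction of Theorem \ref{thm:operator}. In Section \ref{sec:reduction} we let the summands vary independently and pass to a counterexample which minimises a penalised ratio. In Section \ref{sec:stable} we show that its sumsets change by a proportion $O(|A|^{-1/d})$ under suitable small translations, which lets us apply a continuous inequality with the required loss. Section \ref{sec:positive} proves Theorem \ref{thm:positive}. The general plan of combining Freiman's theorem with a continuous inequality comes from \cite{KP2}; other borrowed ideas are credited where they are used.

\section{Preliminary observations}\label{sec:prelim}

Implied constants depend only on the $\lambda_i$ unless we say otherwise. Multiplying all $\lambda_i$ by one element of $K^\times$ changes neither $H$ nor the problem, so we assume that $\lambda_i\in\cO$. Since $\Nm(\mathfrak a)^2\leq|\Nm(\lambda_0\lambda_1)|$, we have $H\geq2^d$. Fix a $\Z$-basis $\omega_1,\dots,\omega_d$ of $\cO$. For $\alpha\in K_\R:=K\otimes_\Q\R$ put $|\alpha|_\infty:=\max_\sigma|\sigma\alpha|$, and let $\cB(t):=\{\alpha\in\cO:|\alpha|_\infty\leq t\}$.

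\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:number}]
We have $|\cB(t)|=c_Kt^d+O(t^{d-1})$ for a constant $c_K>0$. The set $\sum\lambda_i\cB(t)$ lies in
\[
\Bigl\{x\in\mathfrak a:\ |\sigma x|\leq t\sum_i|\sigma\lambda_i|\text{ for all }\sigma\Bigr\},
\]
which has $Hc_Kt^d+O(t^{d-1})$ elements. Take the least integer $t$ with $|\cB(t)|\geq n$ and any $n$-element subset of $\cB(t)$.

For $\lambda=2^{1/d}$ put $M_j:=\lfloor t\lambda^{-j}\rfloor$ for $0\leq j<d$, and $M_{-1}:=2M_{d-1}$. Let $A$ consist of the sums $\sum x_j\lambda^j$ with integers $0\leq x_j<M_j$. Then
\[
\frac{|A+\lambda A|}{|A|}\leq\prod_{j=0}^{d-1}\Bigl(1+\frac{M_{j-1}}{M_j}-\frac1{M_j}\Bigr).
\]
The ratios $M_{j-1}/M_j$ are $\lambda+O(1/t)$ and their product is $\lambda^d$. Hence $\prod(1+M_{j-1}/M_j)=(1+\lambda)^d+O(t^{-2})$. The terms $1/M_j$ lower the product by $\gg1/t$, as required.
\end{proof}

The following lemma passes bounds through extensions. The extra term in it will be needed in Section \ref{sec:positive}.

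\begin{lemma}\label{lem:fibres}
Let $\cT$ be an injective operator on a $\Q$-vector space $M$, and let $M_1$ be an invariant subspace such that $1+\cT$ is injective on $M/M_1$. Let $H\geq2$, $0\leq\vartheta<1$, and suppose that $|X+\cT X|\geq H|X|-C|X|^\vartheta$ for all finite non-empty subsets $X$ of $M_1$ and of $M/M_1$. Then there is $r=r(H,C,\vartheta)$ with the following property. If a finite set $A\subset M$ meets $m$ cosets of $M_1$, and $A''$ is the part of $A$ outside the $r$ most populous ones, then
\[
|A+\cT A|\geq H|A|+\max(|A''|-m,0)-rC|A|^\vartheta.
\]
\end{lemma}
\begin{proof}
Choose $r$ so that $Cx^\vartheta\leq Hx/4$ for $x\geq r$. Let $A_y$, $y\in M/M_1$, be the fibres of $A$, let $s_0$ be the size of the $r$-th largest one (zero if $m<r$), and put $Y_s:=\{y:|A_y|\geq s\}$.

If $s\leq s_0$ is the largest positive integer with $z\in Y_s+\cT Y_s$, put $h(z):=2s-1$; if there is none, put $h(z):=0$. The fibre of $A+\cT A$ over $z$ has at least $h(z)$ points, because $|X+X'|\geq|X|+|X'|-1$ in a torsion-free group. As $|Y_s|\geq r$ for $s\leq s_0$,
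\[
\sum_zh(z)\geq H\sum_{1\leq s\leq s_0}|Y_s|+\frac H2\sum_{2\leq s\leq s_0}|Y_s|-C|A|^\vartheta .
\]
Fewer than $r$ fibres have $|A_y|>s_0$. For each of them the fibre of $A+\cT A$ over $z=(1+\cT)y$ has at least $H|A_y|-C|A|^\vartheta\geq h(z)+H(|A_y|-s_0)-C|A|^\vartheta$ points, and these $z$ are distinct. Add up, and use $\sum_{1\leq s\leq s_0}|Y_s|=\sum_y\min(|A_y|,s_0)\geq|A''|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:operator} given Theorem \ref{thm:number}]
View $\R^m$ as a $\Q[x]$-module through $\cT$. If $g$ is the minimal polynomial of an eigenvalue $\lambda$, then $\ker g(\cT)$ contains a copy of $\Q(\lambda)$. This gives the upper bound.

If $0$ is an eigenvalue, the lower bound is trivial. If $-1$ is an eigenvalue and $0$ is not, it follows from $|A+\cT A|\geq2|A|-1$. Suppose that neither is an eigenvalue. The torsion submodule is the direct sum of the modules $\ker g(\cT)^m$, where $g$ runs over the minimal polynomials of the algebraic eigenvalues. So $\R^m$ has a finite filtration in which every quotient is either a $\Q(\lambda)$-vector space, for an algebraic eigenvalue $\lambda$, or torsion-free.

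In quotients of the first kind Theorem \ref{thm:number} gives $|X+\cT X|\geq H^*(\cT)|X|-O(|X|^{1-1/d})$; when $H(\lambda)>H^*(\cT)$ the error is even $O(1)$. A finite subset $X$ of a torsion-free quotient generates a free module, which embeds in $\R$ with $x$ acting as a fixed transcendental number. There $|X+\cT X|/|X|\to\infty$ as $|X|\to\infty$, by \cite{KL}. This proves the last assertion. The first follows by applying Lemma \ref{lem:fibres} along the filtration.
\end{proof}

\section{Reduction to the case of a stable system in a ball}\label{sec:reduction}

Put $\mu_i:=\lambda_i/\lambda_0$. Fix a prime $p\geq3$ such that no ratio of two conjugates of any $\mu_i$ is a primitive $p$-th root of unity. Then $\Q(\mu_i^p)=\Q(\mu_i)$ for all $i$. Let $I:=(\Z/p\Z)^k$, let $s_0:=0$, and let $s_1,\dots,s_k$ be the standard basis of $I$.

\begin{definition}
A \emph{system} is a family $(A_h)_{h\in I}$ of finite non-empty subsets of a $K$-vector space. Its \emph{sums}, its \emph{size} $N$ and its \emph{deficiency} $\eps$ are defined by
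\[
B_g:=\sum_{i=0}^k\lambda_iA_{g+s_i},\qquad N^{d|I|}:=\prod_{h\in I}|A_h|,\qquad \eps:=\log H-\frac1{|I|}\sum_{g\in I}\log\frac{|B_g|}{|A_g|}.
\]
\end{definition}

Products of sums with permuted summands also appear in \cite{CLalg} and \cite[Lemma 2.1]{Y2}. The set $A_h$ occurs in the $k+1$ sums $B_{h-s_i}$, once with each coefficient. The differences $s_i-s_j$ with $i\neq j$ are distinct, so \emph{two different sets of a system occur together in at most one sum}. Clearly $\eps\leq\log H$.

\begin{definition}
Let $0<\eta\leq1$. A system is \emph{$\eta$-stable} if the following hold, where $B_g'$ denotes the sums after the change.
\begin{itemize}
\item[(S1)] If one set $A_h$ is replaced by a non-empty subset of size $(1-x)|A_h|$, then $\prod_g|B'_g|/|B_g|\geq1-(1+\eta)x$.
\item[(S2)] If every $A_h$ is replaced by a finite superset $A_h'$, then $\prod_g|B'_g|/|B_g|\geq\bigl(\prod_h|A'_h|/|A_h|\bigr)^{1-\eta}$.
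\end{itemize}
\end{definition}

\subsection{Freiman's theorem}

We use two classical results, see \cite[Corollary 6.29 and Theorem 5.33]{TV}. The Pl\"unnecke--Ruzsa inequality says that if $|X+Y|\leq C|X|$, then any sum of $a$ copies of $Y$ and $b$ copies of $-Y$ has at most $C^{a+b}|X|$ elements. Freiman's theorem says that a subset $X$ of a torsion-free group with $|X+X|\leq C|X|$ lies in a proper generalised arithmetic progression of rank $O_C(1)$ and size $O_C(|X|)$. The next lemma is a variant of the Freiman-type theorem of \cite{CLalg}; see also \cite[Section 3]{Y2}.

\begin{lemma}\label{lem:ball}
For every system with $\eps\geq0$ there is a system with the same cardinalities $|A_h|$ and $|B_g|$ which has the following properties.
\begin{itemize}
\item It lies in a $K$-vector space $V$ of dimension $O(1)$, spanned by a finitely generated $\cO$-module $\Gamma$.
\item The space $V\otimes_\Q\R$ has a norm with $\|\alpha x\|\leq|\alpha|_\infty\|x\|$ for all $\alpha\in K_\R$.
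\item Writing $\Gamma(s):=\{x\in\Gamma:\|x\|\leq s\}$, we have $0\in A_h\subset\Gamma(1)$ and $|A_h|\asymp|B_g|\asymp|\Gamma(1)|\asymp N^d$ for all $h,g$.
\end{itemize}
If all $A_h$ are equal, they stay equal.
\end{lemma}
\begin{proof}
Translate the sets so that $0\in A_h$. For each $i$ the ratios $|B_g|/|A_{g+s_i}|$ are at least $1$, and their product over $g$ is at most $H^{|I|}$. Since the $s_i$ generate $I$, all $|A_h|$ and $|B_g|$ are $\asymp N^d$.

For sets of size $\asymp N^d$ write $X\sim Y$ if $|X+Y|\ll N^d$. Apply the Pl\"unnecke--Ruzsa inequality to the union of boundedly many sets $Y_j\sim X$. It shows that every bounded signed sum of the $Y_j$ has size $O(N^d)$. In particular $\sim$ is transitive. It is also invariant under dilation. We have $A_h\sim\mu_iA_{h+s_i}$, and $p$ such steps give $A_h\sim\mu_i^pA_h$. The numbers $\mu$ with $A_h\sim\mu A_h$ (allowing the constant to depend on $\mu$), together with $0$, form a field. By the choice of $p$ this field is $K$. Hence $X:=\bigcup A_h$ satisfies $X\sim\mu X$ for every fixed $\mu\in K^\times$.

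By Freiman's theorem $X\subset P:=\{\sum_{l\leq m}n_lv_l:|n_l|\leq L_l\}$, where $m\ll1$, the $L_l$ are positive integers and $|P|\ll N^d$. Then $P\sim X$, so $\omega_aP\sim\omega_aX\sim X$ for all $a$. Put
\[
V:=K^m,\quad\Gamma:=\cO^m,\quad\|x\|:=\max_l|x_l|_\infty/L_l,\quad\phi(x):=\sum x_lv_l.
\]
The set $\phi(\Gamma(1))$ lies in a bounded sum of the sets $\omega_aP$. Thus
\begin{equation}\label{eq:model}
X\subset\phi(\Gamma(1)),\qquad|\phi(\Gamma(1))|\ll N^d.
\end{equation}
Note that for $s\ll1$ the set $\Gamma(s)$ is covered by $O(1)$ translates of $\Gamma(1)$, since the ball of radius $s$ is covered by $O(1)$ balls of radius $1/2$.

Let $\Lambda:=\sum|\lambda_i|_\infty$. Suppose that $\phi(x)=0$ for some non-zero $x\in\Gamma(2\Lambda)$. Pass to $V/Kx$, with the image of $\Gamma$, the quotient norm and the induced map $\phi$. A point of the new $\Gamma(1)$ lifts to some $y\in\Gamma$ with $\|y-\alpha x\|\leq1$, where $\alpha\in K_\R$. Rounding $\alpha$ to an element of $\cO$, we get a lift in $\Gamma(O(1))$. So \eqref{eq:model} persists, with a larger constant. After at most $m$ such steps $\phi$ is injective on $\Gamma(\Lambda)$. The preimages of the $A_h$ in $\Gamma(1)$ form the required system.
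\end{proof}

We say that a system \emph{lies in a ball} if it has the properties listed in Lemma \ref{lem:ball}, with the constants given by that lemma. The core of the paper is the following statement.

\begin{proposition}\label{prop:stable}
There are $\eta_0\in(0,1)$ and $C_1,N_0>0$ such that every $\eta$-stable system which lies in a ball and has $\eta\leq\min(\eta_0,\eps)$ and $N\geq N_0$ satisfies $\eps\leq C_1/N$.
\end{proposition}

\subsection{Proposition \ref{prop:stable} implies Theorem \ref{thm:number}}

\begin{proof}[Proof of Theorem \ref{thm:number} given Proposition \ref{prop:stable}]
Suppose that the lower bound fails, and let $C$ be large. Since $(1+u)^{-\eta_0}\geq1-\eta_0u$, there is a set $A$ with $|\sum\lambda_iA|<H|A|(1+C|A|^{-1/d})^{-\eta_0}$. So, for some $\zeta\in(0,\eta_0)$, the functional
\[
\Phi:=-\eps+\eta_0\log(1+C/N)+\zeta\log N
\]
is negative on the system in which every $A_h$ equals $A$. Systems with $\Phi<0$ have bounded size, so $\Phi$ takes only finitely many negative values. Take a system minimising $\Phi$ among all systems in all $K$-vector spaces. By Lemma \ref{lem:ball} we may assume that it lies in a ball. As $\eps\leq\log H$, its size $N$ tends to infinity with $C$.

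Put $\eta_1:=\eta_0C/(N+C)$ and $\eta:=\max(\eta_1,\zeta)\leq\eta_0$. Since $\log(1+u)\geq u/(1+u)$, the inequality $\Phi<0$ gives $\eta\leq\eps$ once $\log N\geq1$. We check that the system is $\eta$-stable.

Enlarging the sets decreases $\log(1+C/N)$. Hence $\eps'\leq\eps+\zeta\log(N'/N)$, which implies (S2). In (S1) we have $N'=(1-x)^\gamma N$ with $\gamma=1/(d|I|)$, and minimality gives
\[
\eps'-\eps\leq\eta_0\log\frac{1+C/N'}{1+C/N}\leq\eta_1\bigl((1-x)^{-\gamma}-1\bigr).
\]
Using $(1-x)^{1-\gamma}\leq1-(1-\gamma)x$, we obtain
\[
\prod_g\frac{|B_g'|}{|B_g|}=(1-x)e^{|I|(\eps-\eps')}\geq1-x-|I|\eta_1\bigl((1-x)^{1-\gamma}-(1-x)\bigr)\geq1-x-\eta_1x.
\]
Now Proposition \ref{prop:stable} gives $\eta_1\leq\eps\leq C_1/N$, that is, $CN/(N+C)\leq C_1/\eta_0$. This is impossible, as both $C$ and $N$ tend to infinity.
\end{proof}

\section{The case of a stable system}\label{sec:stable}

\subsection{A continuous inequality}

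The slicing argument below follows the treatment of the continuous problem in \cite{KP1,KP2,CLalg}. Working over the adeles takes care of the factor $\Nm(\mathfrak a)^{-1}$, for which \cite{CLalg} uses lattice densities.

\begin{lemma}\label{lem:thick}
There is a finite set $F\subset\cO$ containing $0$ with the following property. For every system in a finite-dimensional space $V$ and all $K$-linearly independent $e_1,\dots,e_\nu\in V$,
\[
\prod_g|B_g+Fe_1+\dots+Fe_\nu|\geq H^{\nu|I|}\prod_h|A_h|.
\]
\end{lemma}
\begin{proof}
Let $\mathbb A$ be the adele ring of $K$. Let $D$ be a relatively compact Borel fundamental domain for $\mathbb A/K$, and normalise Haar measure so that $D$ has measure $1$. By compactness $\sum\lambda_i\overline D\subset F+D$ for some finite $F\subset K$. It is enough to prove the inequality for this $F$, since a common denominator of $F$ can be absorbed into the $e_j$.

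Write $V=K^\nu\oplus V_0$ using $e_1,\dots,e_\nu$, and let $G:=(\mathbb A^\nu\times V_0)^I$, with counting measure on $V_0$. Denote all Haar measures by $\mu$. Define automorphisms of $G$ by $(T_ix)_g:=\lambda_ix_{g+s_i}$. The compact set $X:=\prod_h(A_h+\overline D^{\,\nu})$ satisfies
\[
\mu(X)\geq\prod_h|A_h|,\qquad\mu\Bigl(\sum T_iX\Bigr)\leq\prod_g|B_g+Fe_1+\dots+Fe_\nu|.
\]
So it suffices to prove that $\mu(\sum T_iX)\geq H^{\nu|I|}\mu(X)$ for every compact $X\subset G$.

Split $G$ into finitely many $T_i$-invariant factors: one factor $(K_v^\nu)^I$ for each place $v$ which is archimedean or divides $\prod\lambda_i$, and one remaining factor. In each factor, non-empty compact sets satisfy
\begin{equation}\label{eq:factor}
\mu(T_0X_0+\dots+T_kX_k)\geq c\min_i\mu(X_i),
\end{equation}
with the following values of $c$.
\begin{itemize}
\item At an archimedean place given by $\sigma$, the Brunn--Minkowski inequality gives $c=(\sum_i|\sigma\lambda_i|)^{[K_v:\R]\nu|I|}$.
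\item At a prime $\fp$ we keep only the summand with the least $\ord_\fp\lambda_i$, and get $c=\Nm(\fp)^{-\nu|I|\ord_\fp\mathfrak a}$.
\item On the remaining factor $T_0$ preserves measure, so $c=1$.
\end{itemize}
The product of these constants is $H^{\nu|I|}$.

We now add the factors one at a time. Let $G_1$ satisfy \eqref{eq:factor} with constant $c_1$, and let $\mu(\sum T_iY)\geq c_2\mu(Y)$ for all compact $Y\subset G_2$. For compact $X\subset G_1\times G_2$ and $s>0$, let $Y_s$ be the set of points of $G_2$ over which the slice of $X$ has measure at least $s$. It is compact. Over each point of $\sum T_iY_s$ the slice of $\sum T_iX$ has measure at least $c_1s$. Therefore
\[
\mu\Bigl(\sum T_iX\Bigr)\geq c_1\int_0^\infty\mu\Bigl(\sum T_iY_s\Bigr)ds\geq c_1c_2\int_0^\infty\mu(Y_s)\,ds=c_1c_2\mu(X).\qedhere
\]
\end{proof}

\subsection{Growth under translations}

For the rest of this section we fix an $\eta$-stable system which lies in a ball. For finite sets $X\neq\emptyset$ and $W\ni0$, and a vector $w$, put
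\[
\rho_X(W):=\frac{|X+W|}{|X|}-1,\qquad\delta_X(w):=\rho_X(\{0,w\}),
\]
and let $\rho:=\max_g\rho_{B_g}$ and $\delta:=\max_g\delta_{B_g}$. The functions $\delta_X$ and $\delta$ are even and subadditive, and $\rho$ is monotone in $W$. Adding one translate at a time, we see that
\begin{equation}\label{eq:cover}
\rho(\{0,w,\dots,mw\})\leq m\,\delta(w),\qquad\rho(W+W')\leq\sum_{w\in W}\bigl(\delta(w)+\rho(W')\bigr).
\end{equation}

Given $h$ and an enumeration $W=\{w_0=0,w_1,w_2,\dots\}$, define
\[
x_l:=\frac{|(A_h+w_l)\setminus(A_h+\{w_0,\dots,w_{l-1}\})|}{|A_h|}\quad(l\geq1),\qquad\text{so that }\sum_lx_l=\rho_{A_h}(W).
\]
The next proof adapts Petridis's proof of Pl\"unnecke's inequality \cite{Pe}.

\begin{lemma}\label{lem:petridis}
The numbers $u_i:=\rho_{B_{h-s_i}}(\lambda_iW)$ satisfy
\begin{gather}
\max_iu_i\leq(1+\eta)\rho_{A_h}(W),\qquad\sum_iu_i-\sum_{i<j}u_iu_j\leq(1+\eta)\rho_{A_h}(W),\label{eq:P1}\\
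\frac1{k+1}\sum_iu_i\leq(1+2\eta)\rho_{A_h}(W)-\frac12\sum_lx_l(1-x_l).\label{eq:P2}
\end{gather}
\end{lemma}
\begin{proof}
Define $y_{i,l}$ in the same way as $x_l$, but for the set $B_{h-s_i}$ and the vectors $\lambda_iw_l$. Then $u_i=\sum_ly_{i,l}$. Fix $l$ and replace $A_h$ by
\[
A':=\{a\in A_h:\ a+w_l\in A_h+\{w_0,\dots,w_{l-1}\}\},\qquad|A'|=(1-x_l)|A_h|.
\]
Then $B'_{h-s_i}+\lambda_iw_l\subset B_{h-s_i}+\lambda_i\{w_0,\dots,w_{l-1}\}$, so $|B'_{h-s_i}|\leq(1-y_{i,l})|B_{h-s_i}|$. By (S1), or trivially if $A'$ is empty,
\[
\prod_i(1-y_{i,l})\geq1-(1+\eta)x_l.
\]
So both $\max_iy_{i,l}$ and $\sum_iy_{i,l}-\sum_{i<j}y_{i,l}y_{j,l}$ are at most $(1+\eta)x_l$. Summing over $l$ gives \eqref{eq:P1}.

Let $\bar y$ be the mean of the $y_{i,l}$ over $i$, and let $x:=\min(1,(1+\eta)x_l)$. By the AM--GM inequality, $(1-\bar y)^2\geq(1-\bar y)^{k+1}\geq1-x$. Hence
\[
\bar y\leq1-\sqrt{1-x}\leq\tfrac12(x+x^2)\leq\tfrac12(x_l+x_l^2)+2\eta x_l.
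\]
Summing over $l$ gives \eqref{eq:P2}.
\end{proof}

For convex bodies $\rho$ is superadditive. The key point is that stability forces almost the same behaviour. Put
\[
\cE_i(W):=\sum_{l<l'}\rho\Bigl(\frac{\lambda_l}{\lambda_i}W\Bigr)\rho\Bigl(\frac{\lambda_{l'}}{\lambda_i}W\Bigr)+\eta\sum_l\rho\Bigl(\frac{\lambda_l}{\lambda_i}W\Bigr).
\]

\begin{lemma}\label{lem:super}
Let $i\neq j$, and suppose that $\rho(\lambda_lW/\lambda_i)\leq1$ and $\rho(\lambda_lW/\lambda_j)\leq1$ for all $l$. Then
\[
2\rho(W)\leq\rho(W+W)+O\bigl(\cE_i(W)+\cE_j(W)\bigr).
\]
\end{lemma}
\begin{proof}
Choose $g$ with $\rho_{B_g}(W)=\rho(W)$, and put $h:=g+s_i$ and $h':=g+s_j$. Let $a:=\rho_{A_h}(W/\lambda_i)$ and $u_l:=\rho_{B_{h-s_l}}(\lambda_lW/\lambda_i)$. Define $a'$ and $u'_l$ in the same way from $h'$ and $j$. Note that $u_i=u'_j=\rho(W)$. By \eqref{eq:P1} we have $\prod_l(1+u_l)\leq1+a+O(\cE_i)$, and so
\[
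(1-\eta)\log(1+a)\geq\sum_l\log(1+u_l)-O(\cE_i).
\]
The same holds for $a'$ and the $u_l'$, with $\cE_j$.

Replace $A_h$ by $A_h+W/\lambda_i$ and $A_{h'}$ by $A_{h'}+W/\lambda_j$. The only sum containing both sets is $B_g$, and it becomes $B_g+W+W$. So (S2) gives
\[
\log(1+\rho(W+W))+\sum_{l\neq i}\log(1+u_l)+\sum_{l\neq j}\log(1+u'_l)\geq(1-\eta)\log\bigl((1+a)(1+a')\bigr).
\]
After cancellation, $\log(1+\rho(W+W))\geq2\log(1+\rho(W))-O(\cE_i+\cE_j)$. It remains to exponentiate.
\end{proof}

\subsection{The boundary is small}

Fix an integer $q\geq2$ which is divisible in $\cO$ by every $\lambda_i$. We first show that the sums are almost invariant under a macroscopic set of translations.

\begin{lemma}\label{lem:initial}
For every $\kappa>0$ there are $\eta_0,c>0$, depending only on $\kappa$ and the $\lambda_i$, with the following property. If $\eta\leq\eta_0$, and $e\in\Gamma\setminus\{0\}$ has $t:=1/\|e\|\geq1/c$, then $\rho(\cB(ct)e^*)\leq\kappa$ for some $e^*\in K^\times e$.
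\end{lemma}
\begin{proof}
There is an integer $M\ll1$ such that $|X+\Gamma(1)|\leq M|X|$ whenever $X$ is one of the $A_h$ or $B_g$. Let $J$ be large in terms of $\kappa$, and put $W_j:=q^{J-j}\cB(c_0^{J-j}t)e$ for $0\leq j\leq J$. If the constant $c_0>0$ is small enough, then
\[
W_j\subset W_{j+1}\subset\Gamma(1),\qquad\sum_i\lambda_iW_j\subset W_{j+1},\qquad W_j\subset\lambda_iW_{j+1}.
\]
Let $\psi_j$ be the mean of $\log(1+\rho_{B_g}(W_j))$ over $g$. This sequence is non-decreasing and lies in $[0,\log M]$. So we can fix $0<j<J$ with $\psi_{j+1}-\psi_{j-1}\ll1/J$. Let $\varphi\leq\log M$ be the mean of $\log(1+\rho_{A_h}(W_j))$ over $h$. By (S2), $\psi_{j+1}\geq(1-\eta)\varphi$.

For each $h$ choose any enumeration of $W_j$ starting with $0$, and put $\tau_h:=\sum_lx_l(1-x_l)$. By \eqref{eq:P2} and the concavity of the logarithm,
\[
\frac1{k+1}\sum_i\log\bigl(1+\rho_{B_{h-s_i}}(W_{j-1})\bigr)\leq\log\bigl(1+\rho_{A_h}(W_j)\bigr)+2\eta-\frac{\tau_h}{2M}.
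\]
Averaging over $h$ gives $\psi_{j-1}\leq\varphi+2\eta-\sum_h\tau_h/(2M|I|)$. Hence there is $\tau\ll1/J+\eta$ such that
\begin{equation}\label{eq:zero-one}
\sum_lx_l(1-x_l)\leq\tau\quad\text{for every $h$ and every such enumeration of $W_j$.}
\end{equation}

Put $f:=q^{J-j}e$ and $q_0:=(2M)!$. We may assume that $t$ is large in terms of $J$. Fix $h$ and a basis element $\omega_a$. The vectors $m\omega_af$ with $0\leq m\leq2M$ lie in $W_j$, so the corresponding $2M+1$ translates of $A_h$ have a union of size at most $M|A_h|$. By inclusion--exclusion, two of them share at least $|A_h|/(2M)$ points. Thus $\delta_{A_h}(m\omega_af)\leq1-1/(2M)$ for some $1\leq m\leq2M$. Taking $w_1=m\omega_af$ in \eqref{eq:zero-one} improves this to $\delta_{A_h}(m\omega_af)\leq2M\tau$. Therefore $\delta_{A_h}(q_0\omega_af)\leq2Mq_0\tau\leq1/2$, provided $J$ is large and $\eta_0$ is small.

For a suitable $t_1\gg c_0^Jt$ the box $W':=\{q_0\sum n_a\omega_af:|n_a|\leq t_1\}$ lies in $W_j$. Enumerate $W_j$ so that $W'$ comes first and each non-zero element of $W'$ differs from an earlier one by some $\pm q_0\omega_af$. All the corresponding $x_l$ are at most $1/2$, so \eqref{eq:zero-one} gives $\rho_{A_h}(W')\leq2\tau$ for every $h$. By \eqref{eq:P1}, $\rho(\lambda_0W')\leq4\tau\leq\kappa$. We can take $e^*:=\lambda_0q_0f$.
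\end{proof}

Next we descend from the macroscopic scale to the unit scale. Lemma \ref{lem:super} involves division by the $\lambda_i$, so its error terms live on a finer lattice. This is why the proof has two steps.

\begin{lemma}\label{lem:descent}
Suppose that $e^*\neq0$ and $\rho(\cB(T)e^*)\leq\kappa$, where $\kappa$ is small enough and $T$ is large enough in terms of the $\lambda_i$. Then $\rho(Fqe^*)\ll1/T+\kappa\eta$, with an implied constant independent of $\kappa$.
\end{lemma}
\begin{proof}
Identify $Ke^*$ with $K$. For $j=1,2$ put $\beta_j:=\max_a\delta(q^j\omega_a)\leq\kappa$. By subadditivity,
\begin{equation}\label{eq:beta}
\delta(q^j\alpha)\ll|\alpha|_\infty\beta_j\qquad(\alpha\in\cO).
\end{equation}
Put $\gamma:=\kappa(\beta_1+\eta)$.

\medskip
\textbf{Step 1:} $\beta_1\ll\beta_2+\gamma$.

By the Chinese remainder theorem we can fix elements $u_\fp\in\cO$, indexed by the primes $\fp\mid q$, such that $\sum u_\fp=1$ and $\ord_{\fp'}u_\fp\geq\ord_{\fp'}q$ for all primes $\fp'\neq\fp$. It suffices to bound $\delta(w)$ for each $w=qu_\fp\omega_a$.

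Choose $i\neq j$ so that $\ord_\fp\lambda_i\leq\ord_\fp\lambda_j\leq\ord_\fp\lambda_l$ for all $l\neq i$. Comparing valuations, we see that $w\lambda_l/\lambda_i\in q\cO$ for all $l$, and that $w\lambda_l/\lambda_j\in q\cO$ for all $l\neq i$. The one remaining number $w\lambda_i/\lambda_j$ lies in $\cO$.

Let $P_m:=\{0,w,\dots,mw\}$ with $m\ll1$. All the sets $\lambda_lP_m/\lambda_i$ and $\lambda_lP_m/\lambda_j$ lie in $\cB(T)$, so they have $\rho\leq\kappa$. By \eqref{eq:cover} and \eqref{eq:beta}, all of them except $\lambda_iP_m/\lambda_j$ have $\rho\ll\beta_1$. Hence $\cE_i(P_m)+\cE_j(P_m)\ll\gamma$.

Let $m$ be the least power of two with $m\geq q^2$. Applying Lemma \ref{lem:super} to $P_1,P_2,P_4,\dots,P_{m/2}$, we get
\[
m\,\delta(w)\leq\rho(P_m)+O(\gamma).
\]
On the other hand $P_m\subset P_{q-1}+qP_{\lfloor m/q\rfloor}$, so \eqref{eq:cover} gives $\rho(P_m)\leq\frac12q^2\delta(w)+m\,\delta(qw)$. Therefore $\delta(w)\leq2\delta(qw)+O(\gamma)\ll\beta_2+\gamma$.

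\medskip
\textbf{Step 2:} $\beta_2\ll1/T+\gamma$.

Put $t_m:=2^{-m}T/q^2$, and let $m_0$ be the largest $m$ with $t_m\geq\max_a|\omega_a|_\infty$. For $0\leq m\leq m_0$ let $W_m:=q^2\cB(t_m)$ and $a_m:=\rho(W_m)\leq\kappa$. Fix a set $\mathcal R\ni0$ of representatives for $\cO/q\cO$. There is an integer constant $D\geq1$ such that, for $D\leq m\leq m_0$ and all $l,i$,
\[
\lambda_lW_m/\lambda_i\subset\cB(T)\cap(q\mathcal R+W_{m-D}).
\]
By \eqref{eq:cover} and \eqref{eq:beta}, $\rho(\lambda_lW_m/\lambda_i)$ is both at most $\kappa$ and $O(a_{m-D}+\beta_1)$. Since $W_m+W_m\subset W_{m-1}$, Lemma \ref{lem:super} gives a constant $C_2$ with
\begin{equation}\label{eq:rec}
a_m\leq\tfrac12a_{m-1}+C_2(a_{m-D}^2+\gamma)\qquad(D\leq m\leq m_0).
\end{equation}
Assume that $\kappa\leq1$ and $C_2\kappa(3/2)^D\leq1/4$. Using $a_{m-D}^2\leq\kappa a_{m-D}$, induction on $m$ shows that $a_m\leq(2/3)^{m-D}+4C_2\gamma$. So $a_{m-D}^2\ll(4/9)^m+\gamma$, and \eqref{eq:rec} becomes
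\[
2^ma_m\leq2^{m-1}a_{m-1}+O\bigl((8/9)^m+2^m\gamma\bigr).
\]
Summing, we get $a_m\ll2^{-m}+\gamma$. In particular $\beta_2\leq a_{m_0}\ll1/T+\gamma$.

\medskip
The two steps give $\beta_1\ll1/T+\kappa\beta_1+\kappa\eta$. For small $\kappa$ the middle term can be absorbed. Finally, $\rho(Fq)\ll\beta_1$ by \eqref{eq:cover} and \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stable}]
Fix $\kappa$ small enough in terms of the $\lambda_i$, and take $\eta_0$ and $c$ from Lemma \ref{lem:initial}. For linearly independent $e_1,\dots,e_\nu$, Lemma \ref{lem:thick} says that
\begin{equation}\label{eq:thick}
\eps\leq(1-\nu)\log H+\rho(Fe_1+\dots+Fe_\nu).
\end{equation}
Let $e$ be a shortest non-zero vector of $\Gamma$, and put $t:=1/\|e\|$.

We claim that every $e'\in\Gamma\setminus Ke$ has $\|e'\|\gg1$. Otherwise Lemma \ref{lem:initial} applies to both $e$ and $e'$, and yields linearly independent $e_1,e_2$ with $\rho(Fe_1),\rho(Fe_2)\leq\kappa$. Then \eqref{eq:cover} and \eqref{eq:thick} give $\eps\leq-\log H+2|F|\kappa<0$, which contradicts $\eps\geq\eta$.

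Cover the unit ball by $O(1)$ sets of small diameter. By the claim, $\Gamma(1)$ meets only $O(1)$ cosets of $Ke$. Each coset has real dimension $d$, and the points of $\Gamma$ are $1/t$-separated. So $N^d\ll1+t^d$, and $t\gg N$ if $N_0$ is large.

Apply Lemma \ref{lem:initial} to $e$, and then Lemma \ref{lem:descent} with $T=ct$. By \eqref{eq:thick} with $\nu=1$,
\[
\eps\leq\rho(Fqe^*)\leq C_3\Bigl(\frac1{ct}+\kappa\eta\Bigr),
\]
where $C_3$ does not depend on $\kappa$. We may assume that $C_3\kappa\leq1/2$. Since $\eta\leq\eps$, it follows that $\eps\leq2C_3/(ct)\ll1/N$.
\end{proof}

This completes the proofs of Theorems \ref{thm:number} and \ref{thm:operator}.

\section{The case of a totally positive integer}\label{sec:positive}

Let $\lambda$ be as in Theorem \ref{thm:positive}. Embed $K=\Q(\lambda)$ in $\R^d$ by its real embeddings, and multiply vectors coordinatewise. Boxes always have sides parallel to the axes. Put
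\[
\theta:=(1+\lambda)^{-1}\in(0,1)^d,\qquad x\star y:=\theta x+(1-\theta)y.
\]
The coordinates of $\theta$ are distinct, so we may order them as $\theta_1<\dots<\theta_d$. Their product is $1/H$. For $B:=A+\lambda A$ we have $\theta B=A\star A$.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:positive}]
Let $Q:=[0,t]^d$ and $A:=(\xi+\cO)\cap Q$, where $\xi$ is uniformly distributed modulo $\cO$. Then $A$ is a translate of a subset of $\cO$, $|A|\asymp t^d$, and $\theta B\subset(\xi+\theta\cO)\cap Q$. The region $Z:=\{z\in Q:\prod z_j<\prod\theta_j(1-\theta_j)\}$ has volume $\gg\log^{d-1}t$.

If $z=a\star b\in Z$ with $a,b\in A$, then $|a_j-b_j|\leq z_j/(\theta_j(1-\theta_j))$ for all $j$. So $|\Nm(a-b)|<1$, which forces $z=a=b\in A$. Hence, if $\Delta$ is the covolume of $\cO$,
\[
\mathbb E|B|\leq\frac{H\vol(Q\setminus Z)+\vol Z}\Delta=H\,\mathbb E|A|-\frac{(H-1)\vol Z}\Delta.
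\]
Some $\xi$ therefore gives the required set.
\end{proof}

By Dirichlet's unit theorem, multiplication by a unit turns any box of volume $v$ into a box with all sides $\asymp v^{1/d}$. This has two standard consequences. First, the box contains $O(1+v)$ points of $\cO$. Second, let $v\geq1$, and let $\psi$ be a smooth function supported in the box whose derivatives are bounded after the box is rescaled to the unit cube. If $P$ is a union of cosets of a fixed fractional ideal and has density $\varrho$, then Poisson summation gives
\begin{equation}\label{eq:poisson}
\sum_{x\in P}\psi(x)=\varrho\int\psi+O(1/v).
\end{equation}

We shall take limits as follows. Consider a sequence of sets $A'\subset A\subset\cO$, and affine maps $\phi$ with diagonal linear part which divide volumes by $v\to\infty$. Along a subsequence, the counting measures of $\phi(A')$ and $\phi(A'\star A)$, divided by $v$ and $Hv$ respectively, converge weakly to bounded densities $f$ and $h$. We may also assume that $\phi(A)$ converges locally to a closed set $Y$. Clearly $f=0$ almost everywhere outside $Y$. The map $\phi$ commutes with $\star$, and $x\mapsto x\star y$ has Jacobian $1/H$. So the inclusions $A'\star b\subset A'\star A$ give
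\begin{equation}\label{eq:hf}
h(x\star y)\geq f(x)\quad\text{for every $y\in Y$ and almost every $x$.}
\end{equation}
This is a limiting form of the local density inequality of \cite{KP2}.

\begin{lemma}\label{lem:rigid}
We have $h\geq f$ almost everywhere. If $h=f$ almost everywhere and $\int f>0$, then $Y$ is a product of non-degenerate closed intervals and $f$ is almost everywhere constant on $Y$.
\end{lemma}
\begin{proof}
Let $y\in Y$ be a Lebesgue point of both $f$ and $h$. Averaging \eqref{eq:hf} over $x$ near $y$ gives $h(y)\geq f(y)$.

Now let $h=f$, and let $Y_0\subset Y$ be the support of $f\,dx$. By \eqref{eq:hf}, $Y_0\star Y\subset Y_0$. Iterating $x\mapsto x\star y$ shows that $Y\subset Y_0$. Thus $Y\star Y\subset Y$.

Let $\Pi$ be the set of $\pi\in[0,1]^d$ such that $\pi x+(1-\pi)y\in Y$ for all $x,y\in Y$. It is closed, contains $\theta$, and is preserved by products and by $\pi\mapsto1-\pi$. For $\theta_j<\tau<\theta_{j+1}$ the vectors $(1-\theta^m)^{\lfloor\tau^{-m}\rfloor}\in\Pi$ tend to $(1,\dots,1,0,\dots,0)$, with $j$ ones. Hence $Y$ is the product of its projections. Each projection is closed and is preserved by a non-trivial weighted average, so it is an interval. It is non-degenerate since $\int f>0$.

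By \eqref{eq:hf} and Fubini's theorem, $f(z)\geq f(x)$ for almost all pairs with $z\in x\star Y$. This covers almost all pairs from a small neighbourhood of any interior point of $Y$. So $f$ is locally constant in the interior, and hence constant.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:positive}]
Suppose that $(H|A|-|B|)/\log^{d-1}|A|\to\infty$ along a sequence of sets $A$. Then $|A|\to\infty$ and $|B|\leq H|A|$. We pass to subsequences freely.

\medskip
\textbf{Step 1:} we may assume that $0\in A\subset\cB(t)$ with $|A|\gg t^d$.

By Lemma \ref{lem:ball} we may assume that $0\in A\subset\Gamma(1)$ and $|\Gamma(1)|\ll|A|$. Let $e$ be a shortest non-zero vector of $\Gamma$. As $|\Gamma(1)|\to\infty$, we have $\|e\|\to0$. Call the cosets of $Ke$ lines. Each line meeting $A$ contains at least $|\cB(1/\|e\|)|$ points of $\Gamma(2)$, so $A$ meets $o(|A|)$ lines.

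By Theorem \ref{thm:number} and Lemma \ref{lem:fibres}, all but $o(|A|)$ points of $A$ lie on $O(1)$ lines. So there is a fixed number of \emph{heavy} lines, each containing $\gg|A|$ points of $A$, which together contain $(1-o(1))|A|$ points. By Theorem \ref{thm:number}, the lines $(1+\lambda)y$ with $y$ heavy contain all but $o(|A|)$ points of $B$. If $y$ is heavy and $y'$ is any line meeting $A$, then the line $y+\lambda y'$ contains $\gg|A|$ points of $B$. Hence $y\star y'$ is heavy. Iterating, all the lines $y'+\theta^m(y-y')$ are heavy, which forces $y=y'$. Thus $A\subset Ke$.

Identify $Ke$ with $K$. Then $\Gamma\cap K$ is a fractional ideal, and the unit ball lies between a symmetric box and its dilate by $1/d$. Multiplying by an element of $K^\times$, we make the ideal one of finitely many integral ideals, and the sides of the box comparable to each other. Since $|\Gamma(1)\cap K|\asymp|A|$, the sides are $\asymp|A|^{1/d}$.

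\medskip
\textbf{Step 2:} let $Q$ be the smallest box containing $A$, let $\Sigma$ be the group generated by $\lambda A$, and let $P:=A+\Sigma$. Then we may assume that $\Sigma$ has finite index in $\cO$, that $\Sigma$ and $P$ are fixed, that the sides of $Q$ are $\asymp t$, and that $|(P\cap Q)\setminus A|=o(t^d)$.

By the pigeonhole principle there is $m_0\ll1$ such that every $w\in\cB(t/m_0)$ has a multiple $mw\in A-A$ with $1\leq m\leq m_0$. So $\Sigma\supset\Sigma_0:=m_0!\,\lambda\cO$, and we may fix $\Sigma$ and $P$. For each coset $\xi\subset P$ of $\Sigma$ put $A_\xi:=A\cap\xi$ and $B_\xi:=B\cap\xi=A_\xi+\lambda A$. Take limits $f_\xi,h_\xi,Y$ with $A'=A_\xi$ and $\phi(x)=x/t$.

Since $|B|\leq H|A|$, we have $\sum\int h_\xi\leq\sum\int f_\xi$. Also $|B_\xi|\geq|A|$, so $\int h_\xi>0$. By Lemma \ref{lem:rigid}, $Y=\lim Q/t$ is a non-degenerate box and $h_\xi=f_\xi=c_\xi\mathbf 1_Y$ with $c_\xi>0$. In other words, $A_\xi$ and $B_\xi$ are equidistributed, with the same density $c_\xi$, in $Q$ and $(1+\lambda)Q$ respectively. So for every $b\in A$ the set $A_\xi+\lambda b$ contains all but $o(t^d)$ points of $B_\xi\cap(Q+\lambda b)$, uniformly in $b$. Comparing two such translates, we get for every fixed $\tau>0$ that
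\begin{equation}\label{eq:invariant}
\delta_{A_\xi}(\lambda(b-b'))\ll\tau+o(1)\quad\text{whenever }b,b'\in A,\ |b-b'|_\infty\leq\tau t.
\end{equation}

As $A/t$ converges to a box, any two points of $A$ are joined by a chain in $A$ with steps of length at most $\tau t$. So the vectors $\lambda(b-b')$ in \eqref{eq:invariant} generate $\Sigma$. Since $|\Sigma/\Sigma_0|\ll1$, each $\sigma\in\Sigma\cap\cB(\tau t)$ is a sum of $O(1)$ of these vectors and a vector $m_0!\,\lambda w$ with $w\in\cB(O(\tau t))$. For small $\tau$, some multiple $mw$ with $1\leq m\leq m_0$ lies in $A-A$, so \eqref{eq:invariant}, with $O(\tau)$ in place of $\tau$, controls this last vector too. Thus $\delta_{A_\xi}(\sigma)\ll\tau+o(1)$.

On the other hand, by equidistribution, the mean of $|A_\xi\cap(A_\xi+\sigma)|/|A_\xi|$ over these $\sigma$ is at most $c_\xi\operatorname{covol}(\Sigma)+o(1)$. Letting $\tau\to0$, we conclude that $c_\xi$ is the full density of the coset $\xi$.

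\medskip
\textbf{Step 3:} localisation.

We use a dyadic decomposition of the kind familiar from counting points of admissible lattices in boxes \cite{Sk}. Write $Q=\prod[q_j,q_j+\ell_j]$ and
\[
u_j(x):=\log_2\frac{x_j-q_j}{q_j+\ell_j-x_j}.
\]
Fix a smooth $\chi\geq0$, supported in $[-1,1]$ and positive inside, with $\sum_{n\in\Z}\chi(u-n)=1$. For $m\in\Z^d$ put $\psi_m(x):=\prod_j\chi(u_j(x)-m_j)$. These functions form a partition of unity on the interior of $Q$. The support $C_m$ of $\psi_m$ is a box with sides $\asymp2^{-|m_j|}t$ and volume $\asymp v_m:=2^{-\|m\|_1}t^d$. Each value $v_m\geq1$ is taken $O(\log^{d-1}t)$ times. Define the gain
\[
g_m:=\frac1H\sum_{z\in\theta B}\psi_m(z)-\sum_{a\in A}\psi_m(a).
\]

Let $v_*$ be a large constant, to be chosen later, and let $\mathcal M:=\{m:v_m\geq v_*\}$. At every point of $Q$ where $\sum_{\mathcal M}\psi_m<1$, the product over $j$ of the distances to the nearer face in direction $j$ is $O(v_*)$. Near each corner, this region is covered by $O(\log^{d-1}t)$ boxes of volume $O(v_*)$, with sides $2^{-n_j}\ell_j$ and a fixed value of $\sum n_j$. Hence
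\begin{equation}\label{eq:sum-gain}
|B|/H-|A|\geq\sum_{m\in\mathcal M}g_m-O_{v_*}(\log^{d-1}t).
\end{equation}
Rescale $C_m$ to the unit cube and pass to limits. The first part of Lemma \ref{lem:rigid} shows that
\begin{equation}\label{eq:weak}
g_m\geq-\epsilon(v_*)v_m\quad(m\in\mathcal M),\qquad\text{where }\epsilon(v_*)\to0\text{ as }v_*\to\infty.
\end{equation}

Let $C_m^+:=\{x:|u_j(x)-m_j|\leq2\text{ for all }j\}$. Call $m$ \emph{good} if $C_m^+$ contains at most $\kappa v_m$ points of $P\setminus A$, and \emph{bad} otherwise. Here $\kappa>0$ is a small constant.

Let $m$ be good with $v_m$ large, and let $z\in\theta P\cap C_m$. There are $\gg v_m$ points $b\in P\cap C_m^+$ for which $a:=z+\lambda(z-b)$ also lies in $C_m^+$. All but $\kappa v_m$ of them lie in $A$, and for these $a=\theta^{-1}z-\lambda b\in P$. If $\kappa$ is small, one of these points $a$ lies in $A$, and then $z=a\star b\in\theta B$. Thus $\theta B\cap C_m=\theta P\cap C_m$. As $A\subset P$, it follows from \eqref{eq:poisson} that
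\begin{equation}\label{eq:good}
g_m\geq-O(1/v_m)\quad\text{for good }m\in\mathcal M.
\end{equation}

\medskip
\textbf{Claim:} there is $R\geq1$ such that the following holds for all but finitely many sets $A$ of our sequence. For every bad $m$ with $v_m\geq R$ there is $m'$ with $\|m'-m\|_1\leq R$ such that either $m'$ is bad and $v_{m'}\geq2v_m$, or $g_{m'}\geq v_m/R$.

\textbf{Proof of the claim:} Otherwise there is a subsequence with bad indices $m$ violating this for $R\to\infty$. After reflecting coordinates, we may assume that each $m_j$ is constant or tends to $-\infty$. They are not all constant, by Step 2. Take limits $f,h,Y$ with $A'=A$ and $\phi(x)_j:=2^{-m_j}(x_j-q_j)/\ell_j$. The boxes $\phi(Q)$ converge to a product $U\supset Y$ of bounded intervals and at least one half-line $[0,\infty)$.

For fixed $w\in\Z^d$ the rescaled functions $\psi_{m+w}$ converge, and their limits form a partition of unity on the interior of $U$. Since $g_{m+w}\leq o(v_m)$ for every $w$ and $h\geq f$, we get $h=f$ almost everywhere. Every $m+w$ with $v_{m+w}\geq2v_m$ is eventually good. So on the limit of its cell $C_{m+w}$, the function $h$ equals the density $\varrho$ of $P$. By Lemma \ref{lem:rigid}, $f=\varrho\mathbf 1_Y$, where $Y$ is a product of closed intervals containing all these limit cells.

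We show that $Y=U$. Fix a coordinate $j$. If some other coordinate of $U$ is a half-line, then for any value of $w_j$ we can make $v_{m+w}$ large by moving along that half-line. So $Y$ and $U$ have the same $j$-th projection. Otherwise $j$ is the only unbounded coordinate, and the $j$-th projection of $Y$ is unbounded. By the minimality of $Q$, the set $A$ has a point on the face $x_j=q_j$. Its image under $\phi$ stays bounded, so this projection also contains $0$.

Thus $f=\varrho$ on $U$, and $C_m^+$ contains only $o(v_m)$ points of $P\setminus A$. This contradicts the badness of $m$ and proves the claim.

\medskip
\textbf{Step 4:} summation.

Take $v_*\geq R$, and let $\mathcal G:=\{m\in\mathcal M:g_m\geq v_m/(2^RR)\}$. Start from a bad $m$ with $v_m\geq2^Rv_*$ and apply the claim repeatedly. After some number $l\geq0$ of steps of the first kind and one step of the second kind, we reach $m'\in\mathcal G$ with $\|m-m'\|_1\leq R(l+1)$ and $v_m\leq2^{R-l}v_{m'}$. The series $\sum_l2^{-l}(2R(l+1)+1)^d$ converges. Hence
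\[
\sum_{m\in\mathcal M\text{ bad}}v_m\leq C_R\sum_{m\in\mathcal G}g_m+O_{R,v_*}(\log^{d-1}t),
\]
where $C_R$ does not depend on $v_*$. Choose $v_*$ so that $\epsilon(v_*)C_R\leq1$. By \eqref{eq:weak} and \eqref{eq:good},
\[
\sum_{m\in\mathcal M}g_m\geq\sum_{m\in\mathcal G}g_m-\epsilon(v_*)\sum_{m\in\mathcal M\text{ bad}}v_m-O\Bigl(\sum_{m\in\mathcal M}\frac1{v_m}\Bigr)\geq-O(\log^{d-1}t).
\]
Together with \eqref{eq:sum-gain}, this gives $H|A|-|B|=O(\log^{d-1}|A|)$ along our subsequence, a contradiction.
\end{proof}

\end{document}
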